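\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\rank}{\mathop{\mathrm{rank}}\nolimits}
\newcommand{\Rbin}{\rank_{\mathrm{bin}}}
\newcommand{\Dcc}{\mathsf{D}}
\newcommand{\Rcc}{\mathsf{R}}
\newcommand{\Qcc}{\mathsf{Q}^*}
\newcommand{\CIS}{\mathrm{CIS}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\bf On the Randomized and Quantum Communication Complexity of Clique vs.\ Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the clique vs.\ independent set problem, one player holds a clique of a known graph on $k$ vertices, the other holds an independent set, and they have to decide whether the two sets intersect. Yannakakis (STOC,~1988) solved the problem deterministically with $O(\log^2 k)$ bits. We prove that his protocol is optimal up to a constant factor, even among bounded-error quantum protocols with unlimited shared entanglement. Equivalently, we construct $0,1$ matrices whose ones can be partitioned into at most $k$ rectangles and whose quantum communication complexity is $\Omega(\log^2 k)$. This determines the worst-case complexity of the problem in both the randomized and the quantum model. In particular, it removes the $\log\log k$ factors from the randomized lower bound of G\"o\"os, Jayram, Pitassi, and Watson (ICALP,~2017), and it extends the recent quadratic lower bound of Pabbaraju (2026) for the log-rank conjecture from deterministic to quantum protocols. The matrices are explicit and are built from systems of linear equations over $\F_2$.
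\end{abstract}

\section{Introduction}

A $0,1$ matrix $M$ defines a communication problem in which Alice gets a row $x$, Bob gets a column $y$, and Bob has to output $M_{x,y}$. We are interested in three measures of its complexity.
\begin{itemize}
\item The {\em deterministic} communication complexity $\Dcc(M)$ is the least number of bits that suffices for a deterministic protocol that is correct on all inputs.
\item The {\em randomized} communication complexity $\Rcc(M)$ is the analogous quantity for players who share random coins and may err with probability $1/3$ on each input.
\item The {\em quantum} communication complexity $\Qcc(M)$ is the analogous quantity for players who exchange qubits, share an arbitrary entangled state, and may err with probability $1/3$ on each input.
\end{itemize}
None of the three restricts the number of rounds, and it holds that $\Qcc(M) \le O(\Rcc(M))$ and $\Rcc(M) \le \Dcc(M)$.

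The {\em binary rank} of $M$, denoted by $\Rbin(M)$, is the least number of combinatorial rectangles that partition the ones of $M$. It is at least the real rank of $M$, and its logarithm is a lower bound on $\Dcc(M)$. In the other direction, Yannakakis~\cite{Yan91} proved that every matrix $M$ with $\Rbin(M) \le k$, where $k \ge 2$, satisfies
\begin{equation}\label{eq:upper}
\Dcc(M) \le O(\log^2 k).
\end{equation}
His proof goes through the {\em clique vs.\ independent set} problem. For a graph $G$, let $\CIS_G$ be the matrix whose rows are the cliques of $G$, whose columns are the independent sets of $G$, and whose ones are the intersecting pairs. If $G$ has $k$ vertices then $\Rbin(\CIS_G) \le k$. Conversely, every matrix of binary rank $k$ reduces to $\CIS_G$ for some graph $G$ on $k$ vertices.

Whether~\eqref{eq:upper} can be improved was open for a long time. G\"o\"os, Pitassi, and Watson~\cite{GPW18} proved a deterministic lower bound of $\widetilde{\Omega}(\log^2 k)$, where the tilde hides powers of $\log\log k$. Following a super-logarithmic bound of G\"o\"os~\cite{Goos15}, Balodis, Ben-David, G\"o\"os, Jain, and Kothari~\cite{BBGJK21} proved a bound of the same form for co-non-deterministic protocols. Recently, Pabbaraju~\cite{Pab26} removed the hidden factors and obtained the optimal bound $\Omega(\log^2 k)$ in both of these models. His result also gives the largest known gap between $\Dcc(M)$ and the logarithm of the real rank of $M$, two quantities that are polynomially related according to the log-rank conjecture~\cite{LS88}.

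These results leave open the possibility that a protocol that is allowed to err can beat~\eqref{eq:upper}. Indeed, lower bounds on covers by rectangles do not apply to such protocols, as the equality problem shows. For randomized protocols, G\"o\"os, Jayram, Pitassi, and Watson~\cite{GJPW18} proved a lower bound of $\widetilde{\Omega}(\log^2 k)$ (see also~\cite{ABB16}). The quantum model poses a further difficulty: most of its lower bound methods are subsumed by the logarithm of the approximate rank, which in our setting is at most $\log k$. The closest earlier work here is that of Anshu, Ben-David, Garg, Jain, Kothari, and Lee~\cite{ABG17}, who separated $\Qcc(M)$ almost quadratically from the logarithm of the {\em approximate} rank.\footnote{One may try to reach a quantum bound of the form $(\log k)^{2-o(1)}$ in terms of the binary rank by combining the method of~\cite{ABG17} with the separation of approximate degree from certificate complexity due to Bun and Thaler~\cite{BT17}. Each of these two ingredients loses more than a constant factor.} To the best of our knowledge, a tight bound was not known in either of the two bounded-error models.

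\subsection{Our Contribution}

We show that neither randomness nor quantum communication improves on~\eqref{eq:upper} by more than a constant factor. Call $M$ an {\em XOR matrix} if $M_{x,y} = f(x+y)$ for some function $f:\F_2^m \to \{0,1\}$.

\begin{theorem}\label{thm:main}
For every sufficiently large integer $k$, there exists an XOR matrix $M$ satisfying
\[ \Rbin(M) \le k \qquad\mbox{and}\qquad \Qcc(M) \ge \Omega(\log^2 k). \]
\end{theorem}

\noindent
The proof gives somewhat more: for every fixed $b$, the theorem remains true when the allowed error probability is raised from $1/3$ to $1/2-(\log k)^{-b}$. Since the real rank does not exceed the binary rank, the matrices satisfy $\Qcc(M) \ge \Omega(\log^2 \rank_{\mathbb{R}}(M))$. Thus, the quadratic lower bound of~\cite{Pab26} for the log-rank conjecture holds for quantum protocols as well.

In the language of graphs, we obtain the following.

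\begin{theorem}\label{thm:CIS}
The maximum of $\Rcc(\CIS_G)$ and the maximum of $\Qcc(\CIS_G)$, taken over all graphs $G$ on $k$ vertices, are both $\Theta(\log^2 k)$.
\end{theorem}

\subsection{Overview of Proofs}

We use the {\em cheat sheet} method of Aaronson, Ben-David, and Kothari~\cite{ABK16}, in the form of the lookup functions of Anshu et al.~\cite{ABB16}. The players hold additive shares of an instance $z$ and of a table with $L$ cells. An instance has at most one {\em address}, which can be proved by a short certificate, and the output is $1$ if the cell at this address contains such a certificate. An instance may have many certificates, but the cell holds only one of them. Hence, certificates that can be checked with $O(n)$ bits give a matrix of binary rank $L \cdot 2^{O(n)}$. If the players cannot learn anything about the address with $o(n^2)$ communication, and if $L$ is a large enough power of $n$, then one expects that they cannot find the relevant cell.

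The customary way to obtain that many addresses is to take $\log L$ independent copies of a hard Boolean problem. This multiplies the length of a certificate by $\log L$, so it cannot lead to a tight bound. We need a single problem with polynomially many outcomes, certificates of length $O(n)$, and complexity $\Omega(n^2)$.

Linear algebra supplies such a problem. Consider $O(n)$ linear equations over $\F_2$ in $O(n)$ variables, together with $n$ additional affine functions of these variables. An address is a set $a$ of $c$ of the functions, where $c$ is a constant. A certificate for $a$ consists of a solution at which precisely the functions of $a$ are equal to $1$, and, for each function of $a$, a linear combination of the equations showing that it equals $1$ at {\em every} solution. The solution takes care of all the $n-c$ other functions at once. As a result, $c+1$ vectors suffice to single out one of $\binom{n}{c}$ mutually exclusive addresses.

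To see that the address is hard to find, we write the instance as a $3n \times 3n$ matrix. Adding a random matrix of rank at most $n$ to a fixed matrix that encodes $a$ almost always produces an instance with address $a$. On the other hand, protocols of cost $o(n^2)$ distinguish such a low-rank matrix from a uniform one only with exponentially small advantage. This is a variant of the lower bounds for the matrix rank problem of Sun and Wang~\cite{SW12} and of Sherstov and Storozhenko~\cite{SS24}, and we give a short proof by polynomial interpolation.

It remains to turn a hidden address into a quantum lower bound. Here we follow the information-theoretic argument of~\cite{ABG17}. Their result is formulated for independent copies of a Boolean function, so we state and prove the version that we need in full.

\subsection{Outline}

Section~\ref{sec:prelim} describes the quantum model and the standard tools that we use. Section~\ref{sec:lookup} introduces lookup matrices and states the lower bound for them, which is proved in Appendices~\ref{app:lookup} and~\ref{app:cut}. Section~\ref{sec:matrices} contains the construction and the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:graphs} derives Theorem~\ref{thm:CIS}.

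\section{Preliminaries}\label{sec:prelim}

All logarithms are to base $2$, and all Hilbert spaces have finite dimension. We write $\|\cdot\|$ for the Euclidean norm of a vector and $\|\cdot\|_1$ for the trace norm of an operator.

\subsection{Quantum Communication Complexity}

A {\em quantum protocol of cost $T$} starts from a pure state $\Phi$ that does not depend on the inputs and whose qubits are divided between Alice and Bob. It proceeds in $T$ steps. In each step, a predetermined player applies to the qubits in their possession a unitary that depends on their input, and then hands one qubit to the other player. The same player may act in consecutive steps. Finally, Bob accepts or rejects according to a two-outcome measurement of his qubits, which may depend on his input. The protocol {\em computes $M$ with advantage $\gamma$} if it accepts every $1$-entry of $M$ with probability at least $1/2+\gamma$ and every $0$-entry with probability at most $1/2-\gamma$. The quantity $\Qcc(M)$ is the least cost of a protocol with advantage $1/6$.

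\begin{definition}\label{def:pseudo}
A distribution $\mu$ on $\F_2^d$ is {\em $(T,\delta)$-pseudorandom} if for every quantum protocol of cost at most $T$, the acceptance probabilities $P(x,y)$ satisfy
\[ \Big| \E_{x,\; z \sim \mu} P(x,x+z) - \E_{x,y} P(x,y) \Big| \le \delta, \]
where $x$ and $y$ are uniform in $\F_2^d$ and $x,y,z$ are independent.
\end{definition}

\noindent
Both input distributions are invariant under exchanging the two players. Hence, the same inequality holds for protocols in which the final measurement is made by Alice.

\subsection{Quantum Information}

The following facts can be found in~\cite{Wat18}.

\begin{fact}\label{fact:basic}\leavevmode
\begin{enumerate}
\item\label{itm:contract} A quantum channel does not increase the trace norm of a Hermitian operator. Unit vectors $\psi,\phi$ satisfy $\|\psi\psi^*-\phi\phi^*\|_1 \le 2\|\psi-\phi\|$.
\item\label{itm:helstrom} (Holevo--Helstrom) The largest difference between the acceptance probabilities of a two-outcome measurement on states $\rho$ and $\rho'$ is $\frac12\|\rho-\rho'\|_1$.
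\item\label{itm:uhlmann} (Uhlmann, Fuchs--van de Graaf) Let $\psi,\psi'$ be pure states of a system with two parts, and let $\rho,\rho'$ be their reduced states on one part. Then some unitary $W$ on the other part satisfies $\|W\psi-\psi'\| \le \|\rho-\rho'\|_1^{1/2}$.
\end{enumerate}
\end{fact}

We also use the standard observation that a short protocol reveals little about a typical cell of a long table.

\begin{lemma}\label{lemma:index}
Suppose that Alice's input consists of independent random variables $U_1,\ldots,U_L$ and that Bob's input is fixed. Let $B$ denote Bob's qubits after at most $T$ steps of a quantum protocol, and let $\omega$ be the joint state of $U_1,\ldots,U_L$ and $B$. Then
\[ \frac1L \sum_{j=1}^L \|\omega_{U_jB} - \omega_{U_j}\otimes\omega_B\|_1 \le 2\sqrt{T/L}. \]
\end{lemma}

\begin{proof}
The mutual information between Alice's input and Bob's qubits is initially zero. It grows by at most $2$ when Bob receives a qubit and does not grow otherwise (see~\cite{CDNT98}). By independence and the chain rule, $\sum_j I(U_j;B) \le I(U_1 \cdots U_L;B) \le 2T$. The quantum Pinsker inequality bounds the $j$th trace norm by $\sqrt{2 I(U_j;B)}$, and the lemma follows from the concavity of the square root.
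\end{proof}

\subsection{Spectral Norm}

For a function $p$ on $\F_2^d$, put $\widehat{p}(w) = \E_z [p(z)(-1)^{\langle w,z\rangle}]$. The {\em spectral norm} of a real-valued $p$ is $\sum_w |\widehat{p}(w)|$. The next lemma is a form of the factorization norm bound of Linial and Shraibman~\cite{LS09}.

\begin{lemma}\label{lemma:spectral}
Let $P(x,y)$, for $x,y \in \F_2^d$, be the acceptance probabilities of a quantum protocol of cost $T$. Then the function $p(z) = \E_x P(x,x+z)$ has spectral norm at most $4^T$.
\end{lemma}

\begin{proof}
Handing over a qubit is the map $\sum_{j \in \{0,1\}} \langle j| \otimes |j\rangle$, whose first factor acts on the sender's side and whose second acts on the receiver's side. By induction, the final state is $\sum_{m \in \{0,1\}^T} (A_m(x) \otimes B_m(y))\Phi$ for operators $A_m(x)$ and $B_m(y)$ of operator norm at most $1$. Let $E_y$ be the measurement operator with which Bob accepts. Then $P(x,y)$ is the sum, over the $4^T$ pairs $(m,m')$, of the terms $\langle \alpha(x),\beta(y)\rangle$, where
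\[ \alpha(x) = \big(A_m(x)^*A_{m'}(x) \otimes I\big)\Phi \quad\mbox{and}\quad \beta(y) = \big(I \otimes B_{m'}(y)^*E_yB_m(y)\big)\Phi \]
are vectors of norm at most $1$. Such a term contributes $\langle \widehat{\alpha}(w),\widehat{\beta}(w)\rangle$ to $\widehat{p}(w)$. By the Cauchy--Schwarz inequality and Parseval's identity, $\sum_w |\langle \widehat{\alpha}(w),\widehat{\beta}(w)\rangle| \le 1$.
\end{proof}

\section{From Hidden Addresses to Communication Complexity}\label{sec:lookup}

This section defines the matrices that we work with and provides the two bounds that will be applied to them.

\begin{definition}\label{def:lookup}
Let $\calA$ be a set of $L$ addresses. A {\em certificate system} of length $\ell$ is a family of sets $K_{a,s} \subseteq \F_2^d$, for $a \in \calA$ and $s \in \F_2^\ell$, such that $K_{a,s} \cap K_{a',s'} = \emptyset$ whenever $a \neq a'$. If $z \in K_{a,s}$, we call $s$ an {\em $a$-certificate} of $z$.

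The rows and columns of the {\em lookup matrix} $M$ of the system are indexed by $\F_2^d \times (\F_2^\ell)^{\calA}$, and
\[ M_{(x,\mathbf{u}),(y,\mathbf{v})} = 1 \iff \mbox{for some $a \in \calA$, $\mathbf{u}_a+\mathbf{v}_a$ is an $a$-certificate of $x+y$}. \]
We refer to $\mathbf{u}_a$ and $\mathbf{v}_a$ as the {\em cells} of Alice and Bob at address $a$.
\end{definition}

\noindent
Every lookup matrix is an XOR matrix. Its binary rank is easy to bound.

\begin{lemma}\label{lemma:upper}
If every non-empty set $K_{a,s}$ is an affine subspace of codimension at most $\ell$, then the lookup matrix $M$ satisfies $\Rbin(M) \le L \cdot 2^{3\ell}$.
\end{lemma}

\begin{proof}
For each of the $L \cdot 2^\ell$ pairs $(a,s)$, consider the set of entries with $x+y \in K_{a,s}$ and $\mathbf{u}_a+\mathbf{v}_a = s$. The union of these sets is the set of ones of $M$. Two of them with different addresses are disjoint by the definition of a certificate system, and two with the same address prescribe different values to $\mathbf{u}_a+\mathbf{v}_a$.

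Each non-empty set has the form $\{(\xi,\zeta) : \lambda(\xi)+\lambda(\zeta) = \theta\}$, where $\xi$ is a row, $\zeta$ is a column, $\lambda$ is a linear map into $\F_2^{2\ell}$, and $\theta$ is fixed. Splitting it according to the value of $\lambda(\xi)$ partitions it into at most $2^{2\ell}$ rectangles.
\end{proof}

The lower bound applies when every address can be planted in a pseudorandom instance. We prove it in Appendix~\ref{app:lookup}, following the strategy of~\cite{ABG17}.

\begin{theorem}\label{thm:lookup}
Let $M$ be the lookup matrix of a certificate system of length $\ell$ with $L$ addresses. Suppose that for every address $a$,
\begin{enumerate}
\item\label{itm:few} every $z \in \F_2^d$ has at most $2^{\ell-1}$ $a$-certificates, and
\item\label{itm:plant} there is a $(T,\delta)$-pseudorandom distribution $\mu_a$ on $\F_2^d$ such that $z \sim \mu_a$ has an $a$-certificate with probability at least $1/2$.
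\end{enumerate}
If a quantum protocol of cost at most $T$ computes $M$ with advantage $\gamma$, then
\[ \gamma \le 16\, T \cdot (T/L)^{1/4} + 28\, T \cdot \delta^{1/4}. \]
\end{theorem}

\section{Binary Rank and Quantum Communication Complexity}\label{sec:matrices}

We first show that random low-rank matrices are pseudorandom. We then define a certificate system in which any address can be planted by such a matrix, and deduce Theorem~\ref{thm:main}. Throughout the section, $r$ is a positive integer, and
\[ n = 3r \qquad\mbox{and}\qquad N = 3n. \]
We identify $\F_2^d$, for $d = N^2$, with the space of $N \times N$ matrices over $\F_2$. The rank of such a matrix is taken over $\F_2$.

\subsection{Random Low-rank Matrices}

The following lemma is a distributional variant of a lower bound of Sherstov and Storozhenko~\cite{SS24}, whose proof also relies on univariate polynomials evaluated along a geometric progression.

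\begin{lemma}\label{lemma:pseudo}
Let $Z_0 \in \F_2^{N \times N}$ be fixed, and let $X,Y \in \F_2^{N \times n}$ be independent and uniform. Then the distribution of $Z_0+XY^\top$ is $(T,\delta)$-pseudorandom for $T = \binom{r}{2}$ and $\delta = 9r \cdot 2^{-r}$.
\end{lemma}

\begin{proof}
Consider a protocol of cost at most $T$ with acceptance probabilities $P(x,y)$, and define $p(Z) = \E_x P(x,x+Z_0+Z)$. This function takes values in $[0,1]$. A shift changes only the signs of the Fourier coefficients, so by Lemma~\ref{lemma:spectral}, the spectral norm of $p$ is at most $2^{r^2-r}$. Consider the real polynomial
\[ q(t) = \sum_{W \in \F_2^{N \times N}} \widehat{p}(W) \cdot t^{\rank(W)}. \]
For independent uniform vectors $g,h \in \F_2^N$, we have
\[ \E (-1)^{\langle W,gh^\top\rangle} = \E (-1)^{g^\top Wh} = \Pr[Wh=0] = 2^{-\rank(W)}. \]
Hence, if $R_j$ is the sum of $j$ independent copies of $gh^\top$, then $q(2^{-j}) = \E p(R_j) \in [0,1]$. The matrix $XY^\top$ is distributed as $R_n$, and $q(0) = \widehat{p}(0) = \E_{x,y} P(x,y)$. Our task is therefore to show that $|q(2^{-n})-q(0)| \le \delta$.

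Let $\widetilde{q}$ consist of the terms of $q$ of degree less than $r$. Then $\widetilde{q}(0) = q(0)$, and
\begin{equation}\label{eq:truncate}
|q(t)-\widetilde{q}(t)| \le 2^{r^2-r} \cdot t^r \le 2^{-r} \qquad \mbox{for all } t \in [0,2^{-r}].
\end{equation}
In particular, $|\widetilde{q}(t_i)| \le 2$ at the $r$ points $t_i = 2^{-r-i}$, $0 \le i < r$. By Lagrange interpolation, $\widetilde{q}(t) = \sum_i \widetilde{q}(t_i)\Lambda_i(t)$, where
\[ \Lambda_i(t) = \Lambda_i(0) \cdot \prod_{j \neq i}\Big(1-\frac{t}{t_j}\Big) \qquad\mbox{and}\qquad \Lambda_i(0) = \prod_{j \neq i}\frac{t_j}{t_j-t_i}. \]
Since $\prod_{m \ge 1}(1-2^{-m}) \ge \frac12\big(1-\sum_{m \ge 2}2^{-m}\big) = \frac14$, we have
\[ |\Lambda_i(0)| = \prod_{j<i}\frac{1}{1-2^{-(i-j)}} \cdot \prod_{j>i}\frac{1}{2^{j-i}-1} \le 4. \]
At $t = 2^{-n} = 2^{-3r}$ it holds that $\sum_j t/t_j \le 2^{-r}$, so the product $\prod_{j \neq i}(1-t/t_j)$ lies in $[1-2^{-r},1]$. Thus $|\Lambda_i(2^{-n})-\Lambda_i(0)| \le 4 \cdot 2^{-r}$ for every $i$, and consequently $|\widetilde{q}(2^{-n})-\widetilde{q}(0)| \le 8r \cdot 2^{-r}$. Together with~\eqref{eq:truncate}, this gives $|q(2^{-n})-q(0)| \le (8r+1) \cdot 2^{-r} \le \delta$.
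\end{proof}

\subsection{The Certificate System}\label{sec:system}

Let $1 \le c \le n$ be an integer. Put $J = \{2n+1,\ldots,3n\}$, and let $\calA$ be the collection of all subsets of $J$ of size $c$, so that $L = \binom{n}{c}$. Let $\one_a \in \F_2^N$ denote the characteristic vector of $a \in \calA$, and let $e_1,\ldots,e_N$ be the standard basis of $\F_2^N$.

Put $\ell = (c+1)N$, and view $s \in \F_2^\ell$ as a sequence $(g,h_1,\ldots,h_c)$ of vectors in $\F_2^N$. We say that $s$ is {\em well formed} for an address $a = \{i_1 < \cdots < i_c\}$ if the first coordinate of $g$ is $1$ and, for every $j \in [c]$, the vector $h_j$ agrees with $e_{i_j}$ on the coordinates of $J$. In this case we define
\[ K_{a,s} = \Big\{ Z \in \F_2^{N \times N} \;\Big|\; Zg = \one_a \mbox{~and~} h_j^\top Z = e_1^\top \mbox{~for all~} j \in [c] \Big\}, \]
and otherwise we define $K_{a,s} = \emptyset$. Every non-empty set $K_{a,s}$ is cut out by $\ell$ linear equations in the entries of $Z$.

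\begin{lemma}\label{lemma:disjoint}
The sets $K_{a,s}$ form a certificate system.
\end{lemma}

\begin{proof}
Suppose that $Z \in K_{a,s} \cap K_{a',s'}$ for distinct addresses $a = \{i_1 < \cdots < i_c\}$ and $a'$. Write $s = (g,h_1,\ldots,h_c)$, and let $g'$ be the first vector of $s'$. As $|a| = |a'|$, there is a $j \in [c]$ with $i_j \notin a'$. Both $s$ and $s'$ are well formed for their addresses, and $a' \subseteq J$, so
\[ 1 = e_1^\top g' = (h_j^\top Z)g' = h_j^\top(Zg') = h_j^\top\one_{a'} = 0, \]
a contradiction.
\end{proof}

For an address $a$, let $\mu_a$ be the distribution of the matrix
\[ Z = \one_a e_1^\top + XY^\top, \]
where $X,Y \in \F_2^{N \times n}$ are independent and uniform.

\begin{lemma}\label{lemma:plant}
A matrix $Z \sim \mu_a$ has an $a$-certificate with probability at least $1-2^{1-n}$.
\end{lemma}

\begin{proof}
A uniform $2n \times n$ matrix over $\F_2$ annihilates a given non-zero vector with probability $2^{-2n}$, so it has rank $n$ with probability at least $1-2^{-n}$. Hence, with probability at least $1-2^{1-n}$, the first $2n$ rows of $X$ span $\F_2^n$, and so do the last $2n$ rows of $Y$. Assume that this happens, and write $a = \{i_1 < \cdots < i_c\}$.

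The first row of $Y$ is a linear combination of its other rows, so there is a vector $g$ with first coordinate $1$ and $Y^\top g = 0$. Similarly, row $i_j$ of $X$ is a linear combination of its first $2n$ rows, so there is a vector $h_j$ that agrees with $e_{i_j}$ on $J$ and satisfies $h_j^\top X = 0$. It follows that
\[ Zg = \one_a(e_1^\top g) = \one_a \qquad\mbox{and}\qquad h_j^\top Z = (h_j^\top\one_a)e_1^\top = e_1^\top, \]
so $(g,h_1,\ldots,h_c)$ is an $a$-certificate of $Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $b \ge 1$, on which the implied constants may depend. We prove the lower bound for protocols with advantage $(\log k)^{-b}$. For large $k$ this is less than $1/6$, so the choice $b=1$ gives the theorem.

Put $c = 4b+11$, and let $r$ be the largest integer for which $n = 3r$ and $\ell = 9(c+1)r$ satisfy $n^c \cdot 2^{3\ell} \le k$. Then $r = \Theta(\log k)$, and $n \ge c$ for large $k$. Let $M$ be the lookup matrix of the system defined in Section~\ref{sec:system}. It is an XOR matrix, and by Lemmas~\ref{lemma:upper} and~\ref{lemma:disjoint},
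\[ \Rbin(M) \le \binom{n}{c} \cdot 2^{3\ell} \le k. \]

We now check the assumptions of Theorem~\ref{thm:lookup}. Item~\ref{itm:few} holds because the first bit of every certificate is $1$. Item~\ref{itm:plant} holds with $T = \binom{r}{2}$ and $\delta = 9r \cdot 2^{-r}$, by Lemmas~\ref{lemma:pseudo} and~\ref{lemma:plant}. Since $T \le n^2$ and $L \ge (n/c)^c$, the advantage of every protocol for $M$ of cost at most $T$ is at most
\[ 16\, c^{c/4} \cdot n^{(10-c)/4} + 28\, n^2 \cdot (9r \cdot 2^{-r})^{1/4} = O(n^{-b-1/4}). \]
For large $k$, this is smaller than $(\log k)^{-b}$. A protocol with the latter advantage thus has cost greater than $\binom{r}{2} = \Omega(\log^2 k)$.
\end{proof}

\section{The Clique vs.\ Independent Set Problem}\label{sec:graphs}

To pass from matrices to graphs, we use the reduction of Yannakakis, whose proof we recall.

\begin{claim}[\cite{Yan91}]\label{claim:reduction}
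For every $0,1$ matrix $M$ with $\Rbin(M) \le k$, there exists a graph $G$ on $k$ vertices such that $\Qcc(M) \le \Qcc(\CIS_G)$.
\end{claim}

\begin{proof}
Let $A_1 \times B_1,\ldots,A_k \times B_k$ be pairwise disjoint rectangles, some possibly empty, whose union is the set of ones of $M$. Let $G$ be the graph on $[k]$ in which distinct $i$ and $j$ are adjacent if $A_i \cap A_j \neq \emptyset$. For a row $x$, the set $\{i : x \in A_i\}$ is a clique. For a column $y$, the set $\{i : y \in B_i\}$ is independent, since disjoint rectangles with a common column have no common row. The two sets intersect if and only if $M_{x,y} = 1$, and each player can form their set without communication.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CIS}]
By Theorem~\ref{thm:main} and Claim~\ref{claim:reduction}, for every large $k$ some graph $G$ on $k$ vertices satisfies $\Qcc(\CIS_G) \ge \Omega(\log^2 k)$, and hence also $\Rcc(\CIS_G) \ge \Omega(\log^2 k)$. The matching upper bounds follow from~\eqref{eq:upper}.
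\end{proof}

\section*{Appendix}
\appendix

\section{Proof of Theorem~\ref{thm:lookup}}\label{app:lookup}

We need the quantum cut-and-paste principle of Jain, Radhakrishnan, and Sen~\cite{JRS03} and of Nayak and Touchette~\cite{NT17}. The form below is proved in Appendix~\ref{app:cut}.

\begin{lemma}\label{lemma:cut}
Consider a quantum protocol of cost $T$ with inputs $i,j \in \{0,1\}$. Let $P_{ij}$ be its acceptance probability, and let $\tau_t^{ij}$ and $\sigma_t^{ij}$ be the reduced states of Alice and Bob, respectively, after $t$ steps. Then
\[ |P_{11}-P_{01}| \le 2\sum_{t=1}^T \Big( \|\sigma_t^{00}-\sigma_t^{10}\|_1^{1/2} + \|\tau_t^{00}-\tau_t^{01}\|_1^{1/2} \Big). \]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lookup}]
Let $\Pi$ be a protocol that computes $M$ with advantage $\gamma$. By adding idle steps, we may assume that its cost is exactly $T$. We will run $\Pi$ with parts of the input in superposition. This means that each such part is stored in a register that stays with its owner and serves only to control, in the standard basis, the owner's operations. Measuring such a register in the standard basis commutes with the steps of the protocol.

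For $x,y \in \F_2^d$ and $a \in \calA$, let $\Pi_{x,y,a}$ be the following protocol on inputs $u,v \in \F_2^\ell$. Alice and Bob run $\Pi$ on $x$ and $y$, with their cells at address $a$ set to $u$ and $v$ respectively, and with each of their other cells in uniform superposition. Let $\tau_t(x,y,a;u,v)$ and $\sigma_t(x,y,a;u,v)$ be the reduced states of Alice and Bob after $t$ steps, including the registers of these other cells.

From now on, $(x,y,a)$ is random: $a \in \calA$ and $x \in \F_2^d$ are uniform and independent, and $y = x+z$, where $z \sim \mu_a$ is independent of $x$. Put
\[ \Delta = 4\sqrt{T/L}+12\sqrt{\delta}. \]
We first show that neither player learns much about the other's cell at address $a$.

\begin{claim}\label{claim:cell}
Let $u,u',v,v' \in \F_2^\ell$ be uniform and independent of each other and of $(x,y,a)$. For every $t \le T$,
\begin{align*}
\E \|\sigma_t(x,y,a;u,v)-\sigma_t(x,y,a;u',v)\|_1 &\le \Delta, \\
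\E \|\tau_t(x,y,a;u,v)-\tau_t(x,y,a;u,v')\|_1 &\le \Delta.
\end{align*}
\end{claim}

\begin{proof}
The distribution of $(x,y,a)$ is symmetric in $x$ and $y$, so it suffices to prove the first inequality.

For $x \in \F_2^d$ and a distribution $\nu$ on $\F_2^d$, let $\Psi^{x,\nu}$ be the pure state after $t$ steps of $\Pi$, where Alice uses $x$, Bob holds $y$ in a register initialized to $\sum_z\sqrt{\nu(z)}\,|x+z\rangle$, and {\em all} cells of both players are in uniform superposition. Let $\rho^{x,\nu}$ be the reduced state of Alice, including her cells. It is the average, over $z \sim \nu$, of the state that she would hold if Bob used the classical value $y = x+z$. Let $\nu_0$ denote the uniform distribution.

Fix an address $a$, and consider the following protocol on inputs $x,y$. The players put all their cells in uniform superposition and run $t$ steps of $\Pi$. Alice then applies the measurement that maximizes the acceptance probability on $\rho^{x,\mu_a}$ minus that on $\rho^{x,\nu_0}$. Since $\mu_a$ is $(T,\delta)$-pseudorandom, Item~\ref{itm:helstrom} of Fact~\ref{fact:basic} gives
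\begin{equation}\label{eq:hidden}
\E_x \|\rho^{x,\mu_a}-\rho^{x,\nu_0}\|_1 \le 2\delta.
\end{equation}

For a pure state $\Psi$ of the same registers, let $\omega_{U_aB}$ be the state obtained by measuring Alice's cell $U_a$ in the standard basis and discarding her other qubits. Here $B$ stands for everything that Bob holds. Define
\[ \kappa_a(\Psi) = \big\| \omega_{U_aB} - 2^{-\ell}I \otimes \omega_B \big\|_1. \]
This quantity is invariant under unitaries on $B$. Both operators inside the norm are images of $\Psi\Psi^*$ under fixed channels, so $|\kappa_a(\Psi)-\kappa_a(\Psi')| \le 4\|\Psi-\Psi'\|$ by Item~\ref{itm:contract} of Fact~\ref{fact:basic}. Item~\ref{itm:uhlmann} now yields
\begin{equation}\label{eq:transfer}
\kappa_a(\Psi^{x,\mu_a}) \le \kappa_a(\Psi^{x,\nu_0}) + 4\|\rho^{x,\mu_a}-\rho^{x,\nu_0}\|_1^{1/2}.
\end{equation}
The state $\Psi^{x,\nu_0}$ does not depend on $a$. Moreover, the states $\omega_{U_aB}$ derived from it do not change if all of Alice's cells are measured before the protocol starts, which turns them into independent uniform random variables. Lemma~\ref{lemma:index} therefore gives $\E_a \kappa_a(\Psi^{x,\nu_0}) \le 2\sqrt{T/L}$ for every $x$. Averaging~\eqref{eq:transfer} and using~\eqref{eq:hidden} with Jensen's inequality, we get
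\begin{equation}\label{eq:kappa}
\E_{x,a} \kappa_a(\Psi^{x,\mu_a}) \le 2\sqrt{T/L}+4\sqrt{2\delta} \le \Delta/2.
\end{equation}

Finally, in the definition of $\kappa_a(\Psi^{x,\mu_a})$, measure also Bob's register for $y$ and his cell at address $a$. This does not increase the trace norm. The resulting operator is block diagonal with respect to the three outcomes $u,y,v$, which are independent given $x$ and $a$. Hence,
\[ \E_{u,y,v} \Big\| \sigma_t(x,y,a;u,v) - \E_{u''}\sigma_t(x,y,a;u'',v) \Big\|_1 \le \kappa_a(\Psi^{x,\mu_a}), \]
where $u,u'',v$ are uniform and $x+y \sim \mu_a$. The claim follows from~\eqref{eq:kappa} and the triangle inequality.
\end{proof}

For every $z$ and $a$, fix an $a$-certificate $s(z,a)$ of $z$ if there is one, and put $s(z,a) = 0$ otherwise. Let $u_0,u_1,v_0 \in \F_2^\ell$ be uniform and independent of each other and of $(x,y,a)$, and define
\[ v_1 = u_1+s(x+y,a). \]
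Conditioned on $(x,y,a)$, each of the triples $(u_0,u_1,v_0)$ and $(u_0,v_0,v_1)$ is uniformly distributed. Let $P_{ij}$ be the probability that $\Pi_{x,y,a}$ accepts $(u_i,v_j)$. Apply Lemma~\ref{lemma:cut} to these four inputs and take expectations. By Claim~\ref{claim:cell} and Jensen's inequality,
\begin{equation}\label{eq:close}
\E |P_{11}-P_{01}| \le 4T\sqrt{\Delta}.
\end{equation}

To bound the left-hand side from below, note that $P_{ij}$ is the acceptance probability of $\Pi$ averaged over the contents of the cells at addresses other than $a$. Consider the event that $x+y$ has an $a$-certificate and that $u_0+v_1$ is not one. The vector $u_0+v_1$ is uniform given $(x,y,a)$, so by the two assumptions of the theorem, this event has probability at least $1/4$.

Suppose that the event occurs. Then $u_1+v_1$ is an $a$-certificate of $x+y$, so all the inputs in the average that defines $P_{11}$ are $1$-entries of $M$, and $P_{11} \ge 1/2+\gamma$. Furthermore, $x+y$ has no certificate for any other address, so all the inputs in the average that defines $P_{01}$ are $0$-entries of $M$, and $P_{01} \le 1/2-\gamma$. It follows that $\E|P_{11}-P_{01}| \ge \gamma/2$. Comparing with~\eqref{eq:close}, we conclude that
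\[ \gamma \le 8T\sqrt{\Delta} \le 16\, T \cdot (T/L)^{1/4} + 28\, T \cdot \delta^{1/4}. \qedhere \]
\end{proof}

\section{Proof of Lemma~\ref{lemma:cut}}\label{app:cut}

\begin{proof}[Proof of Lemma~\ref{lemma:cut}]
Let $\psi_t^{ij}$ be the pure state after $t$ steps on the inputs $i,j$, and put
\[ \alpha_t = \|\sigma_t^{00}-\sigma_t^{10}\|_1^{1/2} \qquad\mbox{and}\qquad \beta_t = \|\tau_t^{00}-\tau_t^{01}\|_1^{1/2}. \]
Write $\psi \approx_\eta \phi$ if $\|\psi-\phi\| \le \eta$. By Item~\ref{itm:uhlmann} of Fact~\ref{fact:basic}, there are unitaries $A_t$ and $B_t$, acting on the qubits held after step $t$ by Alice and by Bob respectively, such that
\[ A_t\psi_t^{00} \approx_{\alpha_t} \psi_t^{10} \qquad\mbox{and}\qquad B_t\psi_t^{00} \approx_{\beta_t} \psi_t^{01}. \]
For $t=0$ we have $\alpha_0 = \beta_0 = 0$, and we take $A_0$ and $B_0$ to be the identity. Define $\epsilon_t = \|\psi_t^{11}-A_tB_t\psi_t^{00}\|$, so that $\epsilon_0 = 0$. We show that for every $t \ge 1$,
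\begin{equation}\label{eq:step}
\epsilon_t \le \epsilon_{t-1}+\alpha_{t-1}+\beta_{t-1}+\alpha_t+\beta_t.
\end{equation}

By symmetry, assume that Alice acts in step $t$, and let $S_i$ be her unitary on input $i$. Then $\psi_t^{ij} = S_i\psi_{t-1}^{ij}$, since handing over a qubit changes only its owner. The unitary $B_{t-1}$ acts on qubits that Bob holds both before and after the step, so it commutes with $S_0$, $S_1$, $A_{t-1}$, and $A_t$. Therefore,
\begin{align*}
\psi_t^{11} = S_1\psi_{t-1}^{11}
&\approx_{\epsilon_{t-1}} S_1B_{t-1}A_{t-1}\psi_{t-1}^{00} \\
&\approx_{\alpha_{t-1}} S_1B_{t-1}\psi_{t-1}^{10} = B_{t-1}\psi_t^{10} \\
&\approx_{\alpha_t} B_{t-1}A_t\psi_t^{00} = A_tS_0B_{t-1}\psi_{t-1}^{00} \\
&\approx_{\beta_{t-1}} A_tS_0\psi_{t-1}^{01} = A_t\psi_t^{01} \\
&\approx_{\beta_t} A_tB_t\psi_t^{00},
\end{align*}
which proves~\eqref{eq:step}. Summing over $t$, we obtain
\[ \|\psi_T^{11}-A_T\psi_T^{01}\| \le \epsilon_T+\beta_T \le 2\sum_{t=1}^T(\alpha_t+\beta_t). \]
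The measurement that Bob makes on input $1$ accepts $\psi_T^{11}$ with probability $P_{11}$. It accepts $A_T\psi_T^{01}$ with probability $P_{01}$, because $A_T$ acts only on Alice's qubits. By Items~\ref{itm:contract} and~\ref{itm:helstrom} of Fact~\ref{fact:basic}, the two probabilities differ by at most $\|\psi_T^{11}-A_T\psi_T^{01}\|$, and the lemma follows.
\end{proof}

\end{document}
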